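\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Sep}{Sep}

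\begin{document}

\title{The Forbidden Intersection Problem of Erd\H{o}s and S\'os\\ for $k\ge Ct$ and all $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g(n,k,t)$ be the largest size of a family of $k$-element subsets of $\{1,\ldots,n\}$ in which no two sets share exactly $t-1$ elements. Let $f(n,k,t)$ be the largest size of a $t$-intersecting family of such subsets, which is given by the Complete Intersection Theorem. Ellis, Keller and Lifshitz proved that $g(n,k,t)=f(n,k,t)$ when $t$ is fixed, $n$ is large, and $k/n$ is bounded away from $0$ and $1/2$.

We prove that there is an absolute constant $C$ such that $g(n,k,t)=f(n,k,t)$ for \emph{every} $n$ as soon as $k\ge Ct$, and that all extremal families are then $t$-intersecting. This settles the case $k\approx n/2$, which was left open for each $t\ge2$, and it allows $t$ to grow linearly with $k$. The result is best possible apart from the value of $C$, which must be at least $3$.
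\end{abstract}

\section{Introduction}

Let $[n]=\{1,\ldots,n\}$. For a set $V$, we denote its power set by $\cP(V)$ and the family of its $k$-element subsets by $\binom Vk$. A family is \emph{$t$-intersecting} if any two of its members have at least $t$ common elements, and $f(n,k,t)$ is the largest size of a $t$-intersecting subfamily of $\binom{[n]}k$. The study of this function began with Erd\H{o}s, Ko and Rado~\cite{EKR}. It was completed by Ahlswede and Khachatrian~\cite{AK}, who showed that the maximum is always attained by one of the \emph{Frankl families}
\[
\K_r=\Big\{A\in\binom{[n]}k:\ |A\cap[t+2r]|\ge t+r\Big\}.
\]

In 1971, Erd\H{o}s and S\'os (see~\cite{Erdos}) asked what can be gained by forbidding only the intersection size $t-1$, and allowing the smaller ones.

\begin{problem}[Erd\H{o}s--S\'os]
Determine the largest size $g(n,k,t)$ of a family $\F\subset\binom{[n]}k$ with $|A\cap B|\ne t-1$ for all $A,B\in\F$.
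\end{problem}

Frankl and F\"uredi~\cite{FF} proved that nothing is gained, that is, $g(n,k,t)=f(n,k,t)$, if $k\ge2t$ and $n\ge n_0(k,t)$. For $k<2t$ and large $n$ this is false. Keller and Lifshitz~\cite{KL} proved the same equality for $C(t)\le k\le n/C(t)$. Our starting point is the following theorem from~\cite{EKL}.

\begin{theorem}[Ellis--Keller--Lifshitz]\label{thm:EKL}
If $\zeta>0$, $n\ge n_0(t,\zeta)$ and $\zeta n<k<(\frac12-\zeta)n$, then $g(n,k,t)=f(n,k,t)$, and the extremal families are copies of Frankl families.
\end{theorem}

Kupavskii and Zakharov~\cite{KZ} were later able to let $t$ grow. They proved the equality for large $k$ when $n=\lceil k^\alpha\rceil$ and $t=\lceil k^\beta\rceil$, where $\beta<1/2$ and $\alpha>1+2\beta$; see also Kupavskii and Noskov~\cite{KN}. For $t=2$, Keevash, Mubayi and Wilson~\cite{KMW} solved the case $k=4$, and Linz~\cite{Linz}, extending a result of Cherkashin~\cite{Ch}, solved the case $3k-3\le n\le k^2-k+1$. Two large regions remained. One is $k=(\frac12-o(1))n$, which is posed as an open problem in~\cite{EKL} and, as far as we know, was unsolved even for $t=2$. The other is the region where $t$ is not small compared with $k$. Our main theorem deals with both.

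\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n,k,t\in\mathbb N$ with $Ct\le k\le n$, and let $\F\subset\binom{[n]}k$ satisfy $|A\cap B|\ne t-1$ for all $A,B\in\F$. Then $|\F|\le f(n,k,t)$, and equality is possible only if $\F$ is $t$-intersecting.
\end{theorem}

The extremal families are therefore exactly those of the Complete Intersection Theorem. Using the Frankl--F\"uredi theorem for the finitely many $k$ with $2t\le k<Ct$, we obtain the whole range $k\ge2t$ for each fixed $t$.

\begin{corollary}
For every $t$ there is $n_0(t)$ such that $g(n,k,t)=f(n,k,t)$ whenever $n\ge n_0(t)$ and $2t\le k\le n$.
\end{corollary}

One might expect Theorem~\ref{thm:main} to hold with $C=2$. It does not: an example in Section~\ref{sec:conc} shows that $C\ge3$. We do not determine the best value of $C$.

The proof rests on three auxiliary theorems. The first is a stability version of the Complete Intersection Theorem for shifted families, with only a polynomial loss.

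\begin{theorem}\label{thm:stab}
Let $2\le t\le k\le n/2$, and let $\A\subset\binom{[n]}k$ be shifted and $t$-intersecting. Then there is $r$ with $|\K_r|=f(n,k,t)$ and
\[
|\A\triangle\K_r|\le5k^2\big(f(n,k,t)-|\A|\big).
\]
\end{theorem}

The second is a removal lemma with an exponentially small error. Here $\mu_p$ is the $p$-biased measure, which gives a set $A\subset[N]$ the weight $p^{|A|}(1-p)^{N-|A|}$.

\begin{theorem}\label{thm:removal}
Let $0<p<1/2$, and let $\A,\B\subset\cP([N])$ satisfy $|A\cap B|\ne1$ for all $A\in\A$, $B\in\B$. Then one can delete from $\A$ and $\B$ subfamilies of total $\mu_p$-measure at most $2\exp(-p(1-2p)^2N/6)$ so that no disjoint pair $A\in\A$, $B\in\B$ remains.
\end{theorem}

The third is needed only when $k/n\to0$. We write $\partial_v\cG$ for the family of $v$-sets that are contained in a member of $\cG$.

\begin{theorem}\label{thm:shadow}
There is an absolute constant $C_0$ such that if $u\ge C_0t$, and $\cG$ is a family of $u$-sets no two of which share exactly $t-1$ elements, then $|\cG|\le C_0^u\,|\partial_{u-t}\cG|$.
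\end{theorem}

Section~\ref{sec:prelim} collects the known results that we use. Theorems~\ref{thm:stab}, \ref{thm:removal} and~\ref{thm:shadow} are proved in Sections~\ref{sec:stab}, \ref{sec:removal} and~\ref{sec:shadow}. Theorem~\ref{thm:main} is proved in Sections~\ref{sec:near} and~\ref{sec:far}, and Section~\ref{sec:conc} discusses the constant $C$.

\subsection{Earlier work behind our tools}

The proof of Theorem~\ref{thm:stab} is a quantitative reading of the exchange argument of Ahlswede and Khachatrian~\cite{AK}, including their use of complements. A sharp stability theorem for arbitrary $t$-intersecting families is proved in~\cite{EKL}, in the range of Theorem~\ref{thm:EKL}. For $k/n$ bounded away from $1/2$ we follow the overall plan of that paper: approximation, then stability, then a local argument. We also borrow its idea of resetting the error after each shift. A related way of undoing compressions was used by Keevash and Long~\cite{KLiso}.

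Razborov~\cite{Raz} showed that two families with no cross intersection of size $1$ span few disjoint pairs, and Kaibel and Weltge~\cite{KW} found a very short proof of a bound of this kind. Lemma~\ref{lem:KW} adapts their induction, with unions and intersections of sections as in Frankl and R\"odl~\cite{FR}. A removal lemma for disjoint pairs was proved by Friedgut and Regev~\cite{FrRe}. Its bounds are too weak for our purpose, and we use instead a strong data processing inequality in the sense of Ahlswede and G\'acs~\cite{AG}.

Frankl and F\"uredi~\cite{FF} proved an inequality like Theorem~\ref{thm:shadow} with an unspecified function of $u$ in place of $C_0^u$. Our proof uses the Frankl--Wilson method~\cite{FW}. Combining that method with the three primes theorem is an idea of Keevash and Long~\cite{KLcodes} (see also~\cite{KSZ}), and our way of joining the primes comes from Zhang's work on direct products of graphs~\cite{Zhang}. Finally, Lemma~\ref{lem:star} uses the spread decomposition of Kupavskii and Zakharov~\cite{KZ}, with a second moment estimate in the spirit of~\cite{MNSZ}.

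\subsection{A sketch of our methods}

Let $\F$ be a counterexample to Theorem~\ref{thm:main}. Call two of its members a \emph{bad pair} if they share fewer than $t-1$ elements.

Suppose first that $k/n$ is close to $1/2$. Let $\F_0$ consist of the sets that lie in a bad pair, and let $\F_1=\F\setminus\F_0$. We count the larger sets that meet every member of $\F_1$ in at least $t$ points but contain none of them. Shifting cannot be applied to $\F$, but it can be applied to $\F_1$, and it does not decrease this count. Theorem~\ref{thm:stab} then bounds the count in terms of $f(n,k,t)-|\F_1|$, which is at most $|\F_0|$. On the other hand, the count includes the upper shadow of $\F_0$, which is larger than $\F_0$ by a factor of about $k/t$ at least. The work lies in making the upper bound precise enough for a contradiction.

If $k/n$ is bounded away from $1/2$, Theorem~\ref{thm:removal} shows that all bad pairs are destroyed by deleting an exponentially small part of $\F$. When $k/n\to0$, we first need Theorem~\ref{thm:shadow} to find the subcubes in which $\F$ is dense. We then extend Theorem~\ref{thm:stab} to families that are not shifted, and finish by showing that every small perturbation of an extremal Frankl family loses more than it gains.

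\section{Prior results and techniques}\label{sec:prelim}

\subsection{Notation}

We write $f=f(n,k,t)$ and
\[
\ell=t-1,\qquad d=k-\ell,\qquad m=n-2k+\ell,
\]
so that $n=\ell+2d+m$. A family is \emph{avoiding} if no two of its members share exactly $\ell$ elements. Passing to complements interchanges $\ell$ and $m$ and keeps $d$. Two families $\A,\B$ are \emph{cross-$t$-intersecting} if $|A\cap B|\ge t$ for all $A\in\A$, $B\in\B$. The \emph{distance} between two sets $A,B$ of equal size is $|A\setminus B|$, and the \emph{Johnson graph} joins the $k$-sets at distance $1$. We write $A+i$ for $A\cup\{i\}$.

For $\A\subset\binom Vk$, we let $\mu(\A)=|\A|/\binom{|V|}k$ be its \emph{density}, and we let $\nabla_u\A$ be the family of $u$-subsets of $V$ that contain a member of $\A$. For $T\subset W\subset V$, the \emph{slice} $\A_W^T=\{A\setminus W:A\in\A,\ A\cap W=T\}$ is a family on the ground set $V\setminus W$. The \emph{link} of $T$ is $\A(T)=\A_T^T$. Logarithms are natural.

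\subsection{The Frankl families}

For $\ell,d,m\ge1$ put $\rho=d\ell/(\ell+m)$, and call an integer $r$ \emph{optimal} if $\rho-1\le r\le\rho$. An optimal $r$ satisfies $0\le r<d$. In this notation the theorem of~\cite{AK} says that $|\K_r|=f$ for each optimal $r$.

\begin{lemma}\label{lem:max}
Let $0\le r<d$ and $S=[t+2r]$. If $P\subset[n]$ satisfies $|P|\le k+m$ and $|P\cap S|<t+r$, then $|A\cap P|\le\ell$ for some $A\in\K_r$.
\end{lemma}

\begin{proof}
We have $n-|P|\ge d$ and $|S\setminus P|\ge r+1$, so some $d$-set disjoint from $P$ has at least $r+1$ points in $S$. Add $\ell$ more points to it, taking them from $S$ for as long as this is possible.
\end{proof}

\subsection{Shifting}

For $i<j$, the shift $\cS_{ij}$ replaces $j$ by $i$ in each member of a family that contains $j$ but not $i$, unless the resulting set is already a member. A family is \emph{shifted} if it is fixed by all shifts. We use the following standard facts; see~\cite{Frankl}.

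Finitely many families can be made shifted by applying the same shifts to all of them. Doing so preserves the number of sets of each size, inclusions between the families, and the properties of being increasing (closed under supersets) and cross-$t$-intersecting. It does not decrease $|\A\cap\B|$ and does not increase $|\nabla_u\A|$. If $A$ and $B$ belong to a shifted $t$-intersecting family, then
\begin{equation}\label{eq:walk}
|A\cap[i]|+|B\cap[i]|\ge i+t\quad\text{for some }i\in[n].
\end{equation}

\subsection{Shadows}

The Kruskal--Katona theorem implies (see~\cite{BT}) that every non-empty $\A\subset\binom Vu$ satisfies
\begin{equation}\label{eq:KK}
\mu(\partial_v\A)\ge\mu(\A)^{v/u}\qquad(0\le v\le u).
\end{equation}
We also need a version for products.

\begin{lemma}\label{lem:prodKK}
Let $\X\subset\binom{V_1}{u_1}\times\binom{V_2}{u_2}$ have density $\beta$, and let $0\le v_i\le\theta u_i$ for $i=1,2$, where $0<\theta<1$. Then the pairs $(Y_1,Y_2)$ with $Y_1\subset X_1$ and $Y_2\subset X_2$ for some $(X_1,X_2)\in\X$ have density at least $\beta^\theta$ in $\binom{V_1}{v_1}\times\binom{V_2}{v_2}$.
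\end{lemma}

\begin{proof}
Let $G(\lambda)$ be the proportion of sets $X_1$ whose fibre in $\X$ has density greater than $\lambda$. Two applications of~\eqref{eq:KK} show that the density in question is at least $\int_0^1\theta\lambda^{\theta-1}G(\lambda)^\theta\,d\lambda$. Since $I(\lambda):=\int_0^\lambda G\ge\lambda G(\lambda)$, the integrand is at least the derivative of $I^\theta$. Finally, $I(1)=\beta$.
\end{proof}

\subsection{Two further theorems}

\begin{theorem}[Frankl--R\"odl~\cite{FR}]\label{thm:FR}
There is $c>0$ such that, for all large $j$, a subfamily of $\binom{[4j]}{2j}$ in which no two sets share exactly $j$ elements has density at most $e^{-cj}$.
\end{theorem}

\begin{theorem}[see~\cite{MMS}]\label{thm:primes}
Every large odd integer $D$ is a sum of three primes, each of which is within $D^{3/5}$ of $D/3$.
\end{theorem}

From a large even $D$ we can first subtract an odd prime in $[D/4,D/2]$. Hence every large integer $D$ is a sum of at most four primes, each at least $D/7$.

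\section{Proof of our stability result for shifted families}\label{sec:stab}

In this section $1\le\ell\le m$ and $\eta=1/(2k^2)$. Call a $t$-intersecting family $\A\subset\binom{[n]}k$ \emph{rigid} if
\[
|\A'\setminus\A|\le(1+\eta)|\A\setminus\A'|
\]
for every $t$-intersecting $\A'\subset\binom{[n]}k$.

\begin{proposition}\label{prop:rigid}
A shifted rigid family $\A$ is equal to $\K_r$ for an optimal $r$.
\end{proposition}

\begin{proof}
Let $s$ be the least integer such that $\A$ is invariant under the permutations of $[n]\setminus[s]$. As $\A$ is neither empty nor all of $\binom{[n]}k$, we have $s\ge1$. Put $N=n-s+1$. For $X\subset[s-1]$ let $\Q_X=\{A\in\binom{[n]}k:A\cap[s-1]=X\}$. Call $X$ \emph{pivotal}, of \emph{type} $x=k-|X|$, if $\A$ contains some but not all of $\Q_X$. Pivotal sets exist by the choice of $s$. If $X$ is pivotal, then $\A\cap\Q_X=\{A\in\Q_X:s\in A\}$ because $\A$ is shifted. This is a proportion $x/N$ of $\Q_X$.

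Call two pivotal sets $X,Y$, possibly equal, \emph{adjacent} if $X\cup Y=[s-1]$ and $|X\cap Y|=\ell$. Their types then satisfy $x+y=N-m$ and $x,y\le d$.

\begin{claim}
If $X$ is pivotal, $\Q_Y$ meets $\A$, and $|X\cap Y|\le\ell$, then $Y$ is pivotal and adjacent to $X$.
\end{claim}

\begin{proof}
Choose $A\in\A\cap\Q_X$ and $B\in\A\cap\Q_Y$ such that $A\setminus[s]$ and $B\setminus[s]$ are final segments of $[n]$, with $s\notin B$ if possible. Let $\psi(i)=|A\cap[i]|+|B\cap[i]|-i$. For $i<s$ we have $\psi(i)\le|X\cap Y|\le\ell$. Also $\psi$ is convex on $[s,n]$, and $\psi(n)=\ell-m<t$. So~\eqref{eq:walk} forces $\psi(s)\ge t$. It follows that $s\in B$ and $\psi(s-1)=\ell$, whence $|X\cap Y|=\ell$ and $X\cup Y=[s-1]$. Now $k-|Y|=N-m-x<N$, so some member of $\Q_Y$ omits $s$. By the choice of $B$, it is not in $\A$.
\end{proof}

Suppose that $\I$ is a collection of pivotal sets with no adjacencies. By the claim, we get a $t$-intersecting family by adding to $\A$ all of $\Q_X$ for each $X\in\I$, and deleting $\Q_Y$ for each $Y$ adjacent to a member of $\I$. We apply rigidity to families of this form.

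Let $W_x$ be the total size of the classes $\Q_X$ with $X$ pivotal of type $x$. Suppose that $W_x>0$ and that $y=N-m-x$ differs from $x$. Taking for $\I$ the pivotal sets of type $x$, we see that one of them has a neighbour, and that $(y+m)W_x\le(1+\eta)yW_y$. In the same way $(x+m)W_y\le(1+\eta)xW_x$. Multiplying these gives $(1+1/d)^2\le(1+\eta)^2$, which is false.

So all pivotal sets have type $(N-m)/2$. This means that $s=t+2r$ for an integer $r\ge0$, and that the pivotal sets have size $\ell+r$ and type $d-r\ge1$. For $i\in[s-1]$ let $\theta_i$ be the proportion of them that omit $i$. Taking these sets for $\I$ gives
\begin{equation}\label{eq:theta}
\theta_i(d-r+m)\le(1+\eta)(1-\theta_i)(d-r).
\end{equation}
The average of the $\theta_i$ is $r/(\ell+2r)$. Hence the integers
\[
\alpha=r(d-r+m)\le(d+m)^2,\qquad\beta=(\ell+r)(d-r)\le(d+\ell)^2
\]
satisfy $\alpha\le(1+\eta)\beta$. Since $\eta\min\{\alpha,\beta\}<1$, we get $\alpha\le\beta$. But $\alpha-\beta=(\ell+m)(r-\rho)$, so $r\le\rho$.

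Up to here we have used only that $\ell,m\ge1$ and $\eta=\frac12(d+\min\{\ell,m\})^{-2}$. We may therefore apply the same argument to the family of complements, with the order of $[n]$ reversed. It shows that $\A$ is invariant under the permutations of $[q]$, where $n-q=m+1+2r'$ and $r'\le d-\rho$. Thus $q=t+2r_0$, with $r_0=d-1-r'\ge\rho-1$. Moreover $q\le s$, since otherwise $\A$ would be invariant under all permutations. So $\rho-1\le r_0\le r\le\rho$, and $r$ is optimal.

Next we show that every $(\ell+r)$-subset of $[s-1]$ is pivotal. This is clear if $q=s$. Otherwise $q=s-2$, $r=\rho\ge1$ and $\alpha=\beta$. If the assertion fails, then by symmetry either every pivotal set omits $s-1$, or every pivotal set contains it. In the first case $\theta_{s-1}=1$, contrary to~\eqref{eq:theta}. In the second case $\theta_1=r/(\ell+2r-1)$, and~\eqref{eq:theta} gives $\alpha\le(1+\eta)(1-\frac1{\ell+r})\beta<\beta$, again a contradiction.

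Thus $\A$ contains every $k$-set $A$ with $s\in A$ and $|A\cap[s]|=t+r$. Being shifted, it contains $\K_r$. By Lemma~\ref{lem:max}, it contains nothing else.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
If $\A$ is not rigid, there is a $t$-intersecting $\A'$ with $|\A'|-|\A|>\eta|\A\setminus\A'|$. Shifting $\A'$ does not decrease $|\A\cap\A'|$, so we may take $\A'$ to be shifted. Repeating this step, we reach a shifted rigid family, which is $\K_r$ for an optimal $r$. Adding up the inequalities gives $|\A\setminus\K_r|\le2k^2(f-|\A|)$. Finally, $|\A\triangle\K_r|=2|\A\setminus\K_r|+f-|\A|$.
\end{proof}

Whenever we apply Theorem~\ref{thm:stab}, we take $r$ to be optimal, as the proof allows.

\section{Proof of our removal lemma}\label{sec:removal}

\subsection{Counting disjoint pairs}

For $\A,\B\subset\cP([N])$, let $E(\A,\B)$ be the set of disjoint pairs in $\A\times\B$. A set $P\subset[N]$ \emph{separates} $(A,B)$ if $A\subset P$ and $B\cap P=\emptyset$. Let $\Sep(\A,\B)$ be the family of sets that separate some pair in $\A\times\B$. For $p<1/2$, let $\nu_p$ be the distribution on disjoint pairs $(A,B)$ in which each point independently lies in $A$, in $B$, or in neither, with probabilities $p$, $p$ and $1-2p$.

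\begin{lemma}\label{lem:KW}
Suppose that $|A\cap B|\ne j$ for all $A\in\A$, $B\in\B$.
\begin{enumerate}
\item[(a)] We have $|E(\A,\B)|\le|\Sep(\A,\B)|\sum_{i<j}\binom Ni$.
\item[(b)] If $j=1$, then $\nu_p(E(\A,\B))\le\max\{2p,1-p\}^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $N$; the cases $N=0$ and $j=0$ are trivial. Let $\A_0=\A_{\{N\}}^\emptyset$ and $\A_1=\A(\{N\})$, and define $\B_0,\B_1$ likewise. The pairs
\[
R_1=(\A_0\cup\A_1,\B_0),\qquad R_2=(\A_0,\B_0\cup\B_1)
\]
have no cross intersection of size $j$, and $R_3=(\A_0\cap\A_1,\B_0\cap\B_1)$ has none of size $j-1$. For disjoint $A,B\subset[N-1]$, let $a_i$ and $b_i$ be the indicators of $A\in\A_i$ and $B\in\B_i$. Then
\begin{equation}\label{eq:bits}
a_0b_0+a_1b_0+a_0b_1\le\max\{a_0,a_1\}b_0+a_0\max\{b_0,b_1\}+a_0a_1b_0b_1.
\end{equation}
Hence $|E(\A,\B)|\le|E(R_1)|+|E(R_2)|+|E(R_3)|$. Also $|\Sep(\A,\B)|=|\Sep(R_1)|+|\Sep(R_2)|$ and $\Sep(R_3)\subset\Sep(R_1)$. Part (a) follows by induction and Pascal's rule.

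If $j=1$ then $a_1b_1=0$, and~\eqref{eq:bits} gives
\[
\nu_p(E(\A,\B))\le p\,\nu_p(E(R_1))+p\,\nu_p(E(R_2))+\max\{0,1-3p\}\,\nu_p(E(\A_0,\B_0)).
\]
Part (b) follows by induction.
\end{proof}

\subsection{An entropy argument}

We write $D(\cdot\|\cdot)$ for relative entropy.

\begin{lemma}\label{lem:sdpi}
Let $0<x<1$ and $\kappa=(1+x)/(3+x)$. Let $B$ be a random subset of a finite set, and obtain $Z$ from $B$ by adding each missing point independently with probability $1/2$. Then $D(Z\|\mu_{(1+x)/2})\le\kappa D(B\|\mu_x)$.
\end{lemma}

\begin{proof}
Suppose first that there is only one point, and that it lies in $B$ with probability $y$. Write $F(y)=D(B\|\mu_x)$ and $G(y)=D(Z\|\mu_{(1+x)/2})$. Both functions vanish at $x$, as do their first derivatives, and
\[
F''(z)=\frac1{z(1-z)},\qquad G''(z)=\frac z{1+z}F''(z).
\]
By Taylor's formula, $G(y)/F(y)$ is the average of $z/(1+z)$ over $z$ between $x$ and $y$, with weight $|y-z|/(z(1-z))$. The corresponding average of $z$ is at most $(1+x)/2$. This is clear if $y<x$, and it holds for $y>x$ because the weight is then decreasing in $z$. As $z/(1+z)$ is increasing and concave, we get $G(y)\le\kappa F(y)$.

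In general, let $B_i$ and $Z_i$ be the indicators of the $i$th point. By the chain rule, the one-point case and the convexity of $F$,
\begin{align*}
D(Z\|\mu_{(1+x)/2})&=\sum_i\E\,G\big(\Pr[B_i=1\mid Z_{<i}]\big)\le\kappa\sum_i\E\,F\big(\Pr[B_i=1\mid Z_{<i}]\big)\\
&\le\kappa\sum_i\E\,F\big(\Pr[B_i=1\mid B_{<i}]\big)=\kappa D(B\|\mu_x).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Regard $E(\A,\B)$ as a bipartite graph. Put non-negative weights on its edges, so that the weight at each vertex is at most the $\mu_p$-measure of that vertex, and so that the total weight $\delta$ is as large as possible. The saturated vertices meet every edge and have total measure at most $2\delta$. It remains to bound $\delta$, which we may assume is positive.

Dividing the weights by $\delta$ gives a distribution on $E(\A,\B)$ whose two marginals have relative entropy at most $\log(1/\delta)$ with respect to $\mu_p$. Among all distributions on $E(\A,\B)$ with these marginals, choose one, $(A,B)$, that minimises $\Delta=D((A,B)\|\nu_p)$. By Lemma~\ref{lem:KW}(b),
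\begin{equation}\label{eq:Delta}
\Delta\ge-N\log\max\{2p,1-p\}\ge p(1-2p)N.
\end{equation}

Let $P$ be a uniformly random set separating $(A,B)$. As a reference measure for triples, we use the same construction with $(A,B)\sim\nu_p$. We write $D(A,P)$, $D(P\mid A)$ and so on for relative entropies with respect to it. Under the reference measure, $A$ and $B$ are independent given $P$.

Given $P$, resample $A$ and $B$ independently from their conditional distributions, obtaining $A'$ and $B'$. These sets are disjoint and have the same marginals as before. By minimality and the chain rule,
\[
\Delta\le D(A',B',P)=D(P)+D(A\mid P)+D(B\mid P)\le D(A,P)+D(B,P).
\]
Given $A$, apply Lemma~\ref{lem:sdpi} on the ground set $[N]\setminus A$, with $Z=[N]\setminus P$ and $x=p/(1-p)$. Then $\kappa=1/(3-2p)$, and
\[
D(A,P)=D(A)+D(P\mid A)\le D(A)+\kappa D(B\mid A)\le\log(1/\delta)+\kappa\Delta.
\]
The same bound holds for $D(B,P)$. Hence $2\log(1/\delta)\ge(1-2\kappa)\Delta\ge(1-2p)\Delta/3$, and~\eqref{eq:Delta} completes the proof.
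\end{proof}

\section{Proof of our shadow inequality}\label{sec:shadow}

Theorem~\ref{thm:shadow} follows from the next lemma, with $D=u-\ell$, and the remark after Theorem~\ref{thm:primes}.

\begin{lemma}
Let $D$ be a sum of $h$ primes, each at least $t$, and let $u\ge D+\ell$. If $\cG$ is a family of $u$-sets with no two at distance $D$, then $|\cG|\le8^{hu}|\partial_{u-t}\cG|$.
\end{lemma}

\begin{proof}
Suppose first that $D=q$ is prime, and let $Y$ be a set of size $u-q-\ell$. The link $\cG(Y)$ is an avoiding family of $(q+\ell)$-sets. The polynomial $R(x)=\prod_{i=0}^{q-2}(x-t-i)$ is non-zero modulo $q$ exactly when $x\equiv\ell$. Since $\ell<q$, the matrix $(R(|A\cap B|))_{A,B\in\cG(Y)}$ is diagonal and invertible modulo $q$. So it is invertible over $\mathbb Q$.

Each column of this matrix, as a function of $A$, is a combination of the functions $\mathbf 1[I\subset A]$ with $|I|\le q-1$. As all the sets $A$ have the same size, it is a rational combination of those with $|I|=q-1$. Hence $|\cG(Y)|\le|\partial_{q-1}\cG(Y)|$. Summing over $Y$ gives $|\cG|\le2^u|\partial_{u-t}\cG|$.

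Now let $h\ge2$, and write $D=D'+q$, where $q$ is one of the primes. By the first case, at most $2^u|\partial_{u-t}\cG|$ members of $\cG$ are at distance $q$ from no member. For each other $A\in\cG$, choose $A'\in\cG$ at distance $q$ from $A$. By averaging, there is a red-blue colouring of the ground set such that, for a proportion at least $4^{-u}$ of these $A$, the set $A\cap A'$ is red and $A\triangle A'$ is blue.

Group these sets $A$ according to their blue part $T$, which has size $q$, and let $\cG_T$ be the family of the red parts in one group. If the red parts of two sets $A,B$ in a group were at distance $D'$, then $A'$ and $B$ would be at distance $D$. So by induction $|\cG_T|\le8^{(h-1)u}|\partial_{u-q-t}\cG_T|$. The sets $T\cup I$ with $I\in\partial_{u-q-t}\cG_T$ are distinct members of $\partial_{u-t}\cG$. Therefore $|\cG|\le(2^u+4^u8^{(h-1)u})|\partial_{u-t}\cG|$, as required.
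\end{proof}

\section{Proof of our forbidden intersection theorem: $k$ close to $n/2$}\label{sec:near}

Suppose that Theorem~\ref{thm:main} is false for every $C$. If $\ell=0$ or $m\le0$, then every avoiding family is $t$-intersecting. If $m<\ell$, we may pass to complements. So there is a sequence of triples $(n,k,t)$ with
\[
1\le\ell\le m,\qquad t/k\to0,
\]
and for each of them an avoiding family $\F\subset\binom{[n]}k$ that is not $t$-intersecting and has $|\F|\ge f$. From now on, all asymptotic notation refers to this sequence, and $k$ is assumed to be large. Passing to a subsequence, we may assume that $p:=k/n$ tends to a limit $p_0\in[0,1/2]$.

In this section we rule out $p_0=1/2$, that is, $m=o(k)$. We may assume that either $m\ge k^{0.01}$ throughout the sequence, or $m<k^{0.01}$ throughout.

\subsection{The slack of a $t$-intersecting family}

For a $t$-intersecting $\A\subset\binom{[n]}k$ and $u\ge k$, let $\A_u^\perp$ be the family of $u$-sets that meet every member of $\A$ in at least $t$ points. It contains $\nabla_u\A$, and we call
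\[
\cU_u(\A)=\A_u^\perp\setminus\nabla_u\A
\]
the \emph{slack} of $\A$. Shifting $\A$ does not decrease $|\A_u^\perp|$ and does not increase $|\nabla_u\A|$. So it does not decrease $|\cU_u(\A)|$.

Given an optimal $r$, write $s=t+2r$, $S=[s]$ and $\cL_a=\{A\in\binom{[n]}k:|A\cap S|=a\}$. We have $s=\Theta(k\ell/m)$, $s\le k+1$ and
\[
|\cL_{t+r}|=\binom s{(s+t)/2}\binom{n-s}{(n-s-m-1)/2}.
\]
Let $\Gamma$ be the maximum of $\binom n{\lfloor n/2\rfloor}/|\cL_{t+r}|$ over the (at most two) optimal $r$. By Stirling's formula,
\begin{equation}\label{eq:Gamma}
\Gamma\le O(\sqrt k)\,e^{O(m^2/k)}.
\end{equation}

\begin{lemma}\label{lem:holes}
Let $\A\subset\binom{[n]}k$ be $t$-intersecting, let $r$ be optimal, and put $\cH=\K_r\setminus\A$. For $k\le u\le k+m$,
\[
|\nabla_u\K_r\setminus\nabla_u\A|\le2\Gamma|\cH|\quad\text{and}\quad|\A_u^\perp\setminus\nabla_u\K_r|\le2\Gamma|\cH|,
\]
and so $|\cU_u(\A)|\le4\Gamma|\cH|$. Moreover, $|\nabla_{k+1}\K_r\setminus\nabla_{k+1}\A|\le3|\cH|$.
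\end{lemma}

\begin{proof}
For the first inequality, join a $u$-set $P$ to a $k$-set $A$ if $A\subset P$. For the second, join them if $|A\cap P|\le\ell$. Each set $P$ that is being counted has a neighbour in $\K_r$ (in the second case by Lemma~\ref{lem:max}), and all its neighbours in $\K_r$ lie in $\cH$. The neighbours of $P$ are the bases of a matroid, so they are connected in the Johnson graph. Hence either $P$ has a neighbour in $\cL_{t+r}$, or all its neighbours lie in $\K_r$.

In a biregular bipartite graph with at least one edge, the neighbourhood of a set is at least as dense as the set itself. Apply this between $\cL_{t+r}$ and the $u$-sets with a given value of $|P\cap S|$, and sum over these values. This shows that there are at most $\binom nu|\cH|/|\cL_{t+r}|$ sets $P$ of the first kind. Applying it to the whole graph shows that there are at most $\binom nu|\cH|/\binom nk$ of the second kind. Each bound is at most $\Gamma|\cH|$.

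For the last statement, each member of $\nabla_{k+1}\K_r$ contains at least $d-r\ge d/2$ members of $\K_r$. Each $k$-set lies in $n-k=(1+o(1))d$ sets of size $k+1$.
\end{proof}

Let $\F_0$ consist of those $A\in\F$ with $|A\cap B|<\ell$ for some $B\in\F$, and let $\F_1=\F\setminus\F_0$. Then $\F_1$ and $\F$ are cross-$t$-intersecting, and
\begin{equation}\label{eq:def}
\F_0\ne\emptyset,\qquad f-|\F_1|\le|\F_0|.
\end{equation}

\begin{lemma}\label{lem:expand}
If $\X\subset\F_0$, then $\nabla_{k+1}\X\subset\cU_{k+1}(\F_1)$ and $|\nabla_{k+1}\X|\ge(d/\ell)|\X|$.
\end{lemma}

\begin{proof}
Fix $B\in\F$. As $A$ moves along a path of the Johnson graph inside $\F$, the number $|A\cap B|$ changes by at most $1$ at each step and never equals $\ell$. So if it starts below $\ell$, it stays below $\ell$. In particular no edge joins $\F_0$ to $\F_1$, which gives the first statement.

Distinct components of $\X$ have disjoint upper shadows in layer $k+1$, so for the second statement we may assume that $\X$ is connected. Then a single $B\in\F$ satisfies $|A\cap B|<\ell$ for all $A\in\X$. Each $A\in\X$ gives at least $d$ sets $A+i$ with $i\in B\setminus A$. Each such set has at most $\ell$ points in $B$, so it arises at most $\ell$ times.
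\end{proof}

\subsection{The case $m\ge k^{0.01}$}

Put $J=\lceil m^{3/2}k^{-1/2}+\log^2k\rceil$. Since $k^{0.01}\le m=o(k)$, we have
\begin{equation}\label{eq:J}
\log(k\Gamma)=o(J),\qquad J\log(en/J)=o(m).
\end{equation}

\begin{proposition}\label{prop:relative}
There is $\R\subset\F_0$ such that $\F\setminus\R$ is $t$-intersecting and $|\R|\le e^{-\Omega(J)}|\F_0|$.
\end{proposition}

\begin{proof}
Let $\cU=\bigcup_{u=k}^{k+m}\cU_u(\F_1)$. Shift $\F_1$, and apply Theorem~\ref{thm:stab}, Lemma~\ref{lem:holes} and~\eqref{eq:def}. This gives
\[
|\cU|\le20(m+1)k^2\Gamma|\F_0|=e^{o(J)}|\F_0|.
\]
So it suffices to find $\R$ with $|\R|\le e^{-\Omega(J)}|\cU|$. Since $\F$ and $\F_1$ are cross-$t$-intersecting, we have the following criterion.
\begin{itemize}
\item[$(*)$] A set of size at most $k+m$ belongs to $\cU$ if it contains one member of $\F$ and meets another in at most $\ell$ points.
\end{itemize}

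\emph{Intersections of size less than $\ell-J$.} For $J<j\le\ell$, let $\cD_j$ consist of those $A\in\F$ for which some $B_A\in\F$ has $|A\cap B_A|=\ell-j$; fix such a $B_A$ for each $A$. Choose disjoint sets $Y,W\subset[n]$ uniformly at random, with $|Y|=k-2j$ and $|W|=4j$. Let
\[
\X=\Big\{X\in\binom W{2j}:\ A:=Y\cup X\in\cD_j\text{ and }W\subset A\triangle B_A\Big\}.
\]
Then
\[
\E\,\mu(\X)=\mu(\cD_j)\binom{d+j}{2j}^2\binom k{2j}^{-1}\binom{n-k}{2j}^{-1}=e^{-o(j)}\mu(\cD_j).
\]
If $X\in\X$, $A=Y\cup X$ and $Z\subset W$, then $|(Y\cup Z)\cap B_A|=\ell-j+|Z\setminus X|$. So no two members of $\X$ share exactly $j$ points, and by $(*)$ we have $Y\cup Z\in\cU$ for each $Z\in\nabla_{3j}\X$. By~\eqref{eq:KK}, applied to complements in $W$, and by Theorem~\ref{thm:FR},
\[
\mu(\nabla_{3j}\X)\ge\mu(\X)^{1/2}\ge e^{cj/2}\mu(\X).
\]
Take expectations and use $\binom n{k+j}=e^{o(j)}\binom nk$. We get $|\cD_j|\le e^{-cj/3}|\cU_{k+j}(\F_1)|$. Delete all the families $\cD_j$ with $j>J$. This removes at most $e^{-cJ/3}|\cU|$ sets.

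\emph{The remaining intersections.} We now go through the sets $L\subset[n]$ with $\ell-J\le|L|<\ell$ one at a time, in order of increasing size. When we reach $L$, let $\cG$ be the current family, and put $j=\ell-|L|$. Choose a maximal matching in the graph of pairs $A,B\in\cG$ with $A\cap B=L$, and delete its vertices. Let $v$ be their number. At the end of this process, the family is $t$-intersecting.

To bound $v$, put $E=E(\cG(L),\cG(L))$ and $\Sigma=\Sep(\cG(L),\cG(L))$, on the ground set $[n]\setminus L$. Each pair in $E$ is separated by exactly $2^{m-j}$ sets. The matching gives $v$ ordered pairs in $E$; let $c(P)$ be the number of these that $P$ separates. Then $P$ separates at least $c(P)^2$ pairs in $E$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:KW}(a),
\[
(2^{m-j}v)^2=\Big(\sum_{P\in\Sigma}c(P)\Big)^2\le|\Sigma|\cdot2^{m-j}|E|\le2^{m-j}|\Sigma|^2\sum_{i<j}\binom ni.
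\]
By~\eqref{eq:J}, it follows that $v\le2^{-m/3}|\Sigma|$.

Let $P\in\Sigma$, and let $P'\in\Sigma$ be its complement in $[n]\setminus L$. Both $P\cup L$ and $P'\cup L$ contain members of $\cG$, and both lie in $\cU$ by $(*)$. After the deletion, at least one of them contains no surviving member. Indeed, surviving sets $A\subset P\cup L$ and $B\subset P'\cup L$ would have $A\cap B\subset L$. Smaller intersections have already been destroyed, so $A\cap B=L$, contrary to the maximality of the matching.

Thus at this step at least $|\Sigma|/2$ sets in $\cU$ cease to contain a member of the current family. This can happen to a given set only once. So the whole process deletes at most $2\cdot2^{-m/3}|\cU|$ sets. All the sets deleted in either stage lie in $\F_0$.
\end{proof}

Let $\R$ be as in Proposition~\ref{prop:relative}, and put $\cG=\F\setminus\R\supset\F_1$. Shift $\F_1$ and $\cG$ together, obtaining shifted families $\A\subset\B$. By Lemma~\ref{lem:expand},
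\[
|\B_{k+1}^\perp|-|\nabla_{k+1}\A|\ge|\nabla_{k+1}\cG|-|\nabla_{k+1}\F_1|\ge\frac d\ell|\F_0\setminus\R|=(1-o(1))\frac d\ell|\F_0|.
\]
On the other hand, $f-|\B|\le|\R|$, so Theorem~\ref{thm:stab} gives an optimal $r$ with $|\K_r\setminus\B|\le5k^2|\R|$. By Lemma~\ref{lem:holes} and~\eqref{eq:J},
\begin{align*}
|\B_{k+1}^\perp|-|\nabla_{k+1}\A|&\le|\B_{k+1}^\perp\setminus\nabla_{k+1}\K_r|+|\nabla_{k+1}\K_r\setminus\nabla_{k+1}\A|\\
&\le2\Gamma|\K_r\setminus\B|+3\big(|\K_r\setminus\B|+|\F_0|\big)=(3+o(1))|\F_0|.
\end{align*}
This is a contradiction, because $d/\ell\to\infty$ and $\F_0\ne\emptyset$.

\subsection{The case $m<k^{0.01}$}

Now $d/\ell\ge k^{0.98}$ and $\Gamma=O(\sqrt k)$. For an optimal $r$ we have $s=\Omega(k^{0.99})$. If $A$ is a random $k$-set, then $|A\cap S|$ has mean $t+r-O(\ell)$ and variance $\Theta(s)$. So $f=(\frac12+o(1))\binom nk$, by the normal approximation to the hypergeometric distribution.

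The factor $d/\ell$ in Lemma~\ref{lem:expand} is smaller than the loss in Theorem~\ref{thm:stab}. We therefore begin with a separate argument, which moves the slack from layer $k+1$ to layer $k$.

\begin{proposition}\label{prop:tiny}
We have $|\F_0|\le e^{-\Omega(k)}\binom nk$.
\end{proposition}

\begin{proof}
Let $\phi(y)=\prod_{1\le i\le y}i/(i-\frac23)$, so that $\phi(y)=O(k^{2/3})$ for $y\le k+1$. For $h\le n$ and $X\subset[h]$, put $x=k-|X|$ and define
\[
w_h(X)=\binom{n-h}x,\qquad w_h'(X)=\phi(x+1)\binom{n-h}{x+1}.
\]
Binomial coefficients outside their usual range are zero, and the weight of a family is the sum of the weights of its members. An \emph{$h$-pair} consists of two increasing, cross-$t$-intersecting families $\A\subset\cC\subset\cP([h])$. The increasing families generated by $\F_1$ and $\F$ form an $n$-pair with $w_n(\A)=|\F_1|$ and, by Lemma~\ref{lem:expand}, $w_n'(\cC\setminus\A)\ge(d/\ell)|\F_0|$.

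\begin{claim}
Suppose that $N:=n-h+1\le n/4$. For every $h$-pair $(\A,\cC)$ there is a random $(h-1)$-pair $(\A',\cC')$ with
\[
\E\,w_{h-1}(\A')\ge w_h(\A),\qquad\E\,w'_{h-1}(\cC'\setminus\A')\ge w_h'(\cC\setminus\A).
\]
\end{claim}

\begin{proof}
We may assume that $\A$ and $\cC$ are shifted. Let $\pi(x)=0$ for $x<0$, let $\pi(x)=(x+\frac13)/N$ for $0\le x<N$, and let $\pi(x)=1$ for $x\ge N$. Call $X,Y\subset[h-1]$ adjacent if $X\cup Y=[h-1]$ and $|X\cap Y|=\ell$. Their types $x=k-|X|$ and $y=k-|Y|$ then satisfy $x+y=N-m$. We construct a random family $\I\subset\cP([h-1])$ with no adjacencies, which contains each set of type $x$ with probability $\pi(x)$.

If $x+y=N-m$ and $x\ne y$, then $\pi(x)+\pi(y)\le1$. We put all sets of type $x$, or all sets of type $y$, into $\I$ on two disjoint events of probabilities $\pi(x)$ and $\pi(y)$. If $x=(N-m)/2\ge0$, choose $i\in[h-1]$ at random. A given set of type $x$ omits $i$ with probability
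\[
\frac12\Big(1-\frac\ell{h-1}\Big)\ge\frac12\Big(1-\frac{m-2/3}N\Big)=\pi(x),
\]
where we used $h-1\ge3N$ and $m-\frac23\ge\ell/3$. So we can put the sets of type $x$ that omit $i$ into $\I$ on an independent event of suitable probability.

Let $\hat X=X+h$ if $X\in\I$, and $\hat X=X$ otherwise. Put $\A'=\{X:\hat X\in\A\}$ and $\cC'=\{X:\hat X\in\cC\}$. If $\hat X\in\A$, then $X+i\in\A$ for all $i\in[h-1]\setminus X$, as $\A$ is increasing and shifted. So $\A'$ is increasing, and likewise $\cC'$. Suppose that $X\in\A'$ and $Y\in\cC'$ have $|X\cap Y|\le\ell$. Then $X,Y\in\I$ and $|X\cap Y|=\ell$. As they are not adjacent, some $i\in[h-1]$ lies in neither. But then $X+i\in\A$ and $Y+h\in\cC$ share only $\ell$ points, which is impossible. Hence $(\A',\cC')$ is an $(h-1)$-pair.

For $X\subset[h-1]$ of type $x$, the definitions give
\begin{align*}
w_{h-1}(X)&=w_h(X)+w_h(X+h),&\pi(x)w_{h-1}(X)&\ge w_h(X+h),\\
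(1-\pi(x))w'_{h-1}(X)&\ge w'_h(X),&\pi(x)w'_{h-1}(X)&\ge w'_h(X+h).
\end{align*}
(The function $\phi$ was chosen to make the last of these an equality.) The first line gives the inequality for $\A'$, since $X\in\A$ implies $X+h\in\A$. The second line gives the inequality for $\cC'\setminus\A'$.
\end{proof}

Apply the claim repeatedly until $n-h=\lfloor n/4\rfloor$, and let $(\A,\cC)$ be the resulting random $h$-pair. Let $\K$ be a random copy of an extremal Frankl family. The $k$-sets $A$ with $A\cap[h]\in\A$, together with those $A\in\K$ with $A\cap[h]\in\cC$, form a $t$-intersecting family. Averaging over $\K$ gives $w_h(\A)+\frac13w_h(\cC\setminus\A)\le f$. By~\eqref{eq:def}, it follows that $\E\,w_h(\cC\setminus\A)\le3|\F_0|$.

If $X$ has type at least $n/16$, then $w'_h(X)\le O(k^{2/3})w_h(X)$. A random $(k+1)$-set has about $n/8$ points outside $[h]$, so by Hoeffding's inequality the sets of smaller type have total $w'_h$-weight at most $e^{-\Omega(k)}\binom nk$. Therefore
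\[
k^{0.98}|\F_0|\le\E\,w'_h(\cC\setminus\A)\le O(k^{2/3})|\F_0|+e^{-\Omega(k)}\binom nk.\qedhere
\]
\end{proof}

Shift $\F_1$ to obtain a shifted family $\A$, take $r$ from Theorem~\ref{thm:stab}, and put $\R=\A\setminus\K_r$ and $\cH=\K_r\setminus\A$. By~\eqref{eq:def} and Proposition~\ref{prop:tiny}, $|\R|\le e^{-\Omega(k)}\binom nk$.

\begin{lemma}
We have $|\cH|\ge(1+\Omega(1))|\R|$.
\end{lemma}

\begin{proof}
We may assume that $\R\ne\emptyset$. Let $\beta_i$ be the density of $\A$ in $\cL_{t+r-i}$. Replacing a point outside $S$ by a point of $S$ defines a biregular graph between consecutive families $\cL_a$. Since $\A$ is shifted, it follows that $\beta_1\ge\beta_2\ge\cdots$.

For $1\le i\le k^{0.6}$, put $b=t+r-i$ and $a=t+r-1+i$. Join $B\in\cL_b$ to $A\in\cL_a$ if
\[
S\setminus A\subset B\cap S\quad\text{and}\quad A\setminus S\subset[n]\setminus(S\cup B).
\]
Joined sets share exactly $\ell$ points. The degree of $B$ is $\binom b\ell\binom{n-s-k+b}m$, and the degree of $A$ is given by the same formula with $a$ in place of $b$. Both $b$ and $n-s-k+b$ are $\Omega(k^{0.99})$, so the ratio of the degrees is $1+o(1)$. Thus $|\cL_a|=(1+o(1))|\cL_b|$.

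In particular $|\cL_{t+r-1}|=\Omega(k^{-1/2})\binom nk$, and so $\beta_1\le e^{-\Omega(k)}$. The neighbours of $\A\cap\cL_b$ lie in $\cH$. By Lemma~\ref{lem:prodKK}, they have density at least $\beta_i^{1-1/n}\ge(1+\Omega(1))\beta_i$ in $\cL_a$. So $|\cH\cap\cL_a|\ge(1+\Omega(1))|\R\cap\cL_b|$.

By Hoeffding's inequality, the families $\cL_{t+r-i}$ with $i>k^{0.6}$ contain at most $\beta_1e^{-\Omega(k^{0.2})}\binom nk=o(|\R|)$ members of $\R$ in all. The lemma follows by summing over $i$.
\end{proof}

Since $|\cH|-|\R|=f-|\F_1|\le|\F_0|$, we conclude that $|\cH|=O(|\F_0|)$. Lemmas~\ref{lem:expand} and~\ref{lem:holes} now give
\[
k^{0.98}|\F_0|\le|\cU_{k+1}(\F_1)|\le|\cU_{k+1}(\A)|\le4\Gamma|\cH|=O(\sqrt k)|\F_0|.
\]
This contradiction rules out $p_0=1/2$.

\section{Proof of our forbidden intersection theorem: $k$ far from $n/2$}\label{sec:far}

We keep the sequence of counterexamples from Section~\ref{sec:near}, and now assume that $p=k/n\to p_0<1/2$. No upper bound on $n$ in terms of $k$ is assumed. An optimal $r$ satisfies $r\le k\ell/m=O(pt)$, so $t+2r=o(k)$ and $p^r=e^{-o(k)}$. We shall often use the estimates
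\begin{equation}\label{eq:sizes}
\binom{n-b}{k-a}=e^{o(k)}p^a\binom nk\quad(0\le a,b=o(k)),\qquad f=e^{o(k)}p^t\binom nk.
\end{equation}
The second follows from the first, because $\binom{n-t}{k-t}\le f\le2^{t+2r}\binom{n-t}{k-t}$.

\subsection{Approximation by a $t$-intersecting family}

\begin{lemma}\label{lem:slices}
Let $|V|=n-o(k)$ and $k_1,k_2=k-o(k)$, and let $0\le j\le\ell$. Suppose that $\A\subset\binom V{k_1}$ and $\B\subset\binom V{k_2}$ have no cross intersection of size $j$. Then they can be made cross-$(j+1)$-intersecting by deleting subfamilies of density $e^{-\Omega(k)}$.
\end{lemma}

\begin{proof}
We destroy the cross intersections of size $i$ for $i=j-1,\ldots,0$ in turn. When we reach $i$, there are none of size $i+1$. So Theorem~\ref{thm:removal} applies to the links $\A(L),\B(L)$ of each $i$-set $L$. The total $\mu_p$-measure deleted is at most
\[
e^{-\Omega(k)}\sum_{i<t}\binom nip^i\le e^{-\Omega(k)}\sum_{i<t}\frac{k^i}{i!}=e^{-\Omega(k)}.
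\]
Each of the layers $\binom V{k_1}$ and $\binom V{k_2}$ has $\mu_p$-measure $e^{-o(k)}$, and the lemma follows.
\end{proof}

If $p\to0$, the density of $\F$ may be much smaller than the error in Lemma~\ref{lem:slices}. The next lemma overcomes this.

\begin{lemma}\label{lem:star}
Let $\cG\subset\binom{[n]}k$ be avoiding, with $|\cG|\ge e^{-o(k)}f$. Then there is a set $T$, with $|T|=o(k)$ and $p^{|T|}\le e^{o(k)}p^t$, that is contained in at least $e^{-o(k)}f$ members of $\cG$.
\end{lemma}

\begin{proof}
If $p_0>0$, take $T=\emptyset$. So assume that $p\to0$, and put $w=\lceil\sqrt{tk}\rceil$.

We remove pieces from $\cG$ until less than half of it remains. At each step, choose a set $Q$ with $|Q|\ge w$ that maximises $p^{-|Q|/2}|\cG_Q|$, where $\cG_Q$ consists of the remaining sets that contain $Q$. Remove the \emph{piece} $\cG_Q$, and call $Q$ its \emph{kernel}. The kernels are distinct. Comparing $Q$ with a random $w$-set gives
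\[
p^{|Q|/2}\binom nk\ge p^{-|Q|/2}|\cG_Q|\ge e^{-o(k)}p^{t+w/2}\binom nk,
\]
so $|Q|=o(k)$. This estimate and those below are uniform over the kernels. By maximality, a uniformly random $A\in\cG_Q$ contains a given set $X\subset[n]\setminus Q$ with probability at most $p^{|X|/2}$. Hence, for any $Z\subset[n]\setminus Q$,
\begin{equation}\label{eq:spread}
\E\,3^{|A\cap Z|}=\sum_{X\subset Z}2^{|X|}\Pr[X\subset A]\le(1+2\sqrt p)^{|Z|}.
\end{equation}

\begin{claim}
The sum of $p^{|Q|}$ over all kernels is at most $e^{o(k)}p^t$.
\end{claim}

\begin{proof}
Let $A,A'$ be independent random members of $\cG_Q$. With probability at least $1/2$, the set $(A\cap A')\setminus Q$ has at most $2k\sqrt p$ elements. There are only $e^{o(k)}$ subsets of $[n]$ that small. So we can fix a set $Q^+\supset Q$ with $|Q^+\setminus Q|\le2k\sqrt p$ and $\Pr[A\cap A'=Q^+]\ge e^{-o(k)}$. Let $\Pi$ be the set of pairs $(A,A')$ in $\cG_Q$ with $A\cap A'=Q^+$.

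Colour $[n]$ red, blue and green uniformly at random. Let $M$ count the pairs in $\Pi$ for which $A\setminus Q^+$ is red and $A'\setminus Q^+$ is blue. For independent random pairs $(A,A'),(B,B')\in\Pi$, we have
\[
\frac{\E M^2}{(\E M)^2}\le\E\,3^{|(A\triangle A')\cap(B\triangle B')|}\le e^{o(k)}(1+2\sqrt p)^{4k}=e^{o(k)}.
\]
For the second inequality, we fixed $Z=B\triangle B'$, dropped the condition $A\cap A'=Q^+$ at a cost of $e^{o(k)}$, and applied~\eqref{eq:spread} to $A$ and to $A'$. Call $Q^+$ \emph{good} if it is green and $M>0$. By the Cauchy--Schwarz inequality, this has probability at least $3^{-|Q^+|}e^{-o(k)}=e^{-o(k)}$.

If $Q_1^+$ and $Q_2^+$ are good, with witnesses $(A_1,A_1')$ and $(A_2,A_2')$, then $Q_1^+\cap Q_2^+=A_1\cap A_2'$. So the good sets form an avoiding family. Their sizes $u$ satisfy $C_0t\le w\le u=o(k)$. By Theorem~\ref{thm:shadow}, at most $C_0^u\binom n{u-t}\le e^{o(k)}p^{t-u}$ good sets have size $u$. Taking expectations, there are at most $e^{o(k)}p^{t-u}$ distinct sets $Q^+$ of size $u$. Each comes from at most $2^u$ kernels $Q$, and these satisfy $p^{|Q|}\le p^{u-2k\sqrt p}=e^{o(k)}p^u$. Summing over $u$ proves the claim.
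\end{proof}

Call a kernel $Q$ \emph{heavy} if $|\cG_Q|\ge\frac14|\cG|\,p^{|Q|}/\sum_{Q'}p^{|Q'|}$, the sum being over all kernels. The pieces with heavy kernels contain at least $|\cG|/4$ sets in all. By the claim, each of them has size at least $e^{-o(k)}p^{|Q|}\binom nk$.

Let $Q_1,Q_2$ be heavy kernels, possibly equal, and put $W=Q_1\cup Q_2$. Let $T_i\supset Q_i$ be the most common value of $A\cap W$ for $A\in\cG_{Q_i}$. By~\eqref{eq:sizes}, the slice $\cG_W^{T_i}$ has density $e^{-o(k)}$, and $p^{|T_i\setminus Q_i|}\ge e^{-o(k)}$. Put $t'=\max\{0,t-|T_1\cap T_2|\}$. If $t'>0$, Lemma~\ref{lem:slices} gives cross-$t'$-intersecting subfamilies of the two slices, both of density $e^{-o(k)}$. The sets that meet a fixed member of one of them in at least $t'$ points have density at most $\binom k{t'}(2p)^{t'}$. So $p^{t'}\ge e^{-o(k)}$ in any case. Since
\[
t\le t'+|Q_1\cap Q_2|+|T_1\setminus Q_1|+|T_2\setminus Q_2|,
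\]
we obtain $p^{|Q_1\cap Q_2|}\le e^{o(k)}p^t$.

Now fix $Q_1$. As $Q_2$ runs over the heavy kernels, $Q_1\cap Q_2$ takes only $e^{o(k)}$ values. One of these values is the required set $T$.
\end{proof}

\begin{proposition}\label{prop:approx}
There is a $t$-intersecting $\cG\subset\F$ with $|\F\setminus\cG|\le e^{-\Omega(k)}f$.
\end{proposition}

\begin{proof}
Take a maximal matching in the graph of pairs $A,B\in\F$ with $|A\cap B|<\ell$, and order each of its pairs. Deleting its vertices leaves a $t$-intersecting family. So if the proposition fails, then along a subsequence the matching has at least $e^{-o(k)}f$ pairs $(A,B)$.

Apply Lemma~\ref{lem:star} to the first members of these pairs, obtaining $T_1$, and keep only the pairs with $T_1\subset A$. Do the same with the second members of the pairs kept, obtaining $T_2$. Let $W=T_1\cup T_2$, and keep only the pairs with the most common value $(T_1',T_2')$ of $(A\cap W,B\cap W)$. At least $e^{-o(k)}f$ pairs remain. By~\eqref{eq:sizes}, the families of their parts $A\setminus W$ and $B\setminus W$ both have density $e^{-o(k)}$.

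Apply Lemma~\ref{lem:slices} to these two families, with $j=\ell-|T_1'\cap T_2'|$. It deletes less than half of each, so some matched pair survives. This pair has $|A\cap B|\ge t$, a contradiction.
\end{proof}

\subsection{Small perturbations of a Frankl family}

By an \emph{extremal copy} we mean a family $\K=\{A\in\binom{[n]}k:|A\cap S|\ge t+r\}$, where $r$ is optimal and $S$ is any set of size $s=t+2r$. We call $S$ its \emph{core}.

\begin{lemma}\label{lem:local}
Fix $c>0$. If $k$ is large, $\K$ is an extremal copy, and $\cG\subset\binom{[n]}k$ is avoiding with $|\cG\setminus\K|\le e^{-ck}f$, then $|\K\setminus\cG|\ge2|\cG\setminus\K|$. Equivalently, $|\cG\setminus\K|\le f-|\cG|$.
\end{lemma}

\begin{proof}
Write $|\cG\setminus\K|=\epsilon f$, where we may assume that $\epsilon>0$. Choose $T\subset S$ with $|T|<t+r$ such that $\B=\cG_S^T$ has at least $2^{-s}\epsilon f$ members. Since $|S\setminus T|\ge r+1$, there is $Z\in\binom S{t+r}$ with $j:=\ell-|Z\cap T|\ge0$. Let $\gamma$ be the density of the $(k-t-r)$-sets $A\subset[n]\setminus S$ that share exactly $j$ points with some member of $\B$. For each such $A$, the set $Z\cup A$ lies in $\K\setminus\cG$. So $|\K\setminus\cG|\ge e^{-o(k)}\gamma f$, by~\eqref{eq:sizes}. As $\epsilon\le e^{-ck}$, it suffices to prove that
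\begin{equation}\label{eq:gamma}
\gamma\ge e^{-o(k)}\epsilon^{1-\Omega(1)}.
\end{equation}

Generate a random $A$ by first choosing a random $j$-set $Y\subset[n]\setminus S$, and then the remaining points. The set $A$ is counted by $\gamma$ if $A\setminus Y$ is disjoint from a member of $\B(Y)$. Applying~\eqref{eq:KK} to the complements of the members of $\B(Y)$, we get
\[
\gamma\ge\E_Y\big[\mu(\B(Y))^\theta\big],\qquad\text{where }\theta=\frac k{n-s-k}\to\frac{p_0}{1-p_0}<1.
\]
If $p_0>0$, there are $e^{o(k)}$ choices of $Y$, and one of them has $\mu(\B(Y))\ge\mu(\B)\ge e^{-o(k)}\epsilon$. This gives~\eqref{eq:gamma}.

If $p_0=0$, each non-zero value of $\mu(\B(Y))^\theta$ is at least $\binom nk^{-\theta}=e^{-o(k)}$. So $\gamma\ge e^{-o(k)}\mu(\partial_j\B)$. Apply Theorem~\ref{thm:shadow} to $\{T\cup B:B\in\B\}$, and sort the sets in its shadow by their intersection with $S$. We find $u\in[k-t-s,k-t]$ with $|\partial_u\B|\ge e^{-O(k)}\epsilon f$. As $\binom{n-s}u\le\binom n{k-t}=e^{o(k)}f$, inequality~\eqref{eq:KK} gives
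\[
\mu(\partial_j\B)\ge\big(e^{-O(k)}\epsilon\big)^{j/u}\ge e^{-o(k)}\epsilon^{1/2}.
\]
So~\eqref{eq:gamma} holds in this case too.
\end{proof}

\subsection{Undoing the shifts}

\begin{proposition}\label{prop:unshift}
Fix $c>0$. If $k$ is large, and $\cG\subset\binom{[n]}k$ is $t$-intersecting with $\Delta:=f-|\cG|\le e^{-ck}f$, then $|\cG\setminus\K|\le\Delta$ for some extremal copy $\K$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:local}, applied with $c/2$, it is enough to find an extremal copy with $|\cG\setminus\K|\le5k^2\Delta$. We use induction on the number of shifts needed to make $\cG$ shifted. If none is needed, apply Theorem~\ref{thm:stab}.

Otherwise, there are $i<j$ and an extremal copy $\K$, with core $S$, such that $|\cS_{ij}\cG\setminus\K|\le\Delta$. Then $|\K\setminus\cS_{ij}\cG|\le2\Delta$. If $S$ contains both or neither of $i$ and $j$, then $|\cG\setminus\K|\le\Delta$ and we are done. So suppose that it contains exactly one. Put $S'=S\setminus\{i,j\}$, and let $\K^i$ and $\K^j$ be the extremal copies with cores $S'+i$ and $S'+j$.

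Let $V$ be the family of $(k-1)$-sets $Y\subset[n]\setminus\{i,j\}$ with $|Y\cap S'|=\ell+r$. Let $V_i=\{Y\in V:Y+i\in\cG\}$, and define $V_j$ likewise. The family $\K^i\cup\K^j$ is symmetric in $i$ and $j$, and $\K^i\setminus\K^j=\{Y+i:Y\in V\}$. Hence
\[
|\cG\setminus\K^j|\le\Delta+|V_i|,\qquad|\cG\setminus\K^i|\le\Delta+|V_j|,\qquad|V\setminus(V_i\cup V_j)|\le2\Delta.
\]

Join $Y,Y'\in V$ if $Y\cap Y'\subset S'\subset Y\cup Y'$. Joined sets share exactly $\ell$ points, so no edge goes from $V_i$ to $V_j$. This graph is the direct product of the Kneser graphs $K(2r+\ell,r)$ and $K(2r'+m,r')$, where $r'=d-1-r$. (Here $K(a,0)$ is a single vertex with a loop.) For $a>2b$, the non-trivial eigenvalues of $K(a,b)$, divided by its degree, have absolute value at most $b/(a-b)$; see~\cite{Lovasz}. So for the product they have absolute value at most $\lambda=1-1/k$.

Let $\alpha,\beta$ be the densities of $V_i,V_j$ in $V$, and put $\epsilon=2\Delta/|V|$. The expander mixing lemma gives
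\[
\alpha\beta\le\lambda^2(1-\alpha)(1-\beta)\le\lambda^2(\beta+\epsilon)(\alpha+\epsilon).
\]
So $\alpha\le\lambda(\alpha+\epsilon)$ or $\beta\le\lambda(\beta+\epsilon)$, which means that $\min\{|V_i|,|V_j|\}\le2k\Delta$. Thus at most $(2k+1)\Delta$ members of $\cG$ lie outside one of $\K^i$ and $\K^j$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:near}, it remains to rule out $p_0<1/2$. Take $\cG\subset\F$ from Proposition~\ref{prop:approx}. Then $f-|\cG|\le|\F\setminus\cG|\le e^{-\Omega(k)}f$. By Proposition~\ref{prop:unshift}, there is an extremal copy $\K$ with $|\F\setminus\K|\le e^{-\Omega(k)}f$. Lemma~\ref{lem:local} now gives $|\F\setminus\K|\le f-|\F|\le0$. So $\F\subset\K$, although $\F$ is not $t$-intersecting. This is the final contradiction.
\end{proof}

\section{Conclusion and open problems}\label{sec:conc}

The following example shows that the constant in Theorem~\ref{thm:main} is at least $3$. In particular, the Frankl--F\"uredi condition $k\ge2t$ is not sufficient when $n$ is arbitrary.

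\begin{proposition}
If $t\le k\le3t-4$, then $g(2k,k,t)>f(2k,k,t)$.
\end{proposition}

\begin{proof}
Here $m=\ell$, so $r=\lceil d/2\rceil-1$ is optimal, and $t+2r\le k$. Let $B$ be a $k$-set disjoint from $[t+2r]$. Every $A\in\K_r$ satisfies $|A\cap B|\le k-t-r=\lfloor d/2\rfloor<\ell$. Hence $\K_r\cup\{B\}$ is avoiding.
\end{proof}

Our proof does not give an explicit value of $C$, and we do not expect that following the constants through it would give a good one. We know of no obstruction beyond the example above.

\begin{problem}
Does Theorem~\ref{thm:main} hold with $C=3$?
\end{problem}

It would also be interesting to know whether Theorem~\ref{thm:stab} holds for families that are not shifted, with a copy of $\K_r$ in place of $\K_r$ and some polynomial in $k$ in place of $5k^2$.

\begin{thebibliography}{99}
\small

\bibitem{AG} R. Ahlswede and P. G\'acs, Spreading of sets in product spaces and hypercontraction of the Markov operator, \emph{Ann. Probab.} 4 (1976), 925--939.

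\bibitem{AK} R. Ahlswede and L. H. Khachatrian, The complete intersection theorem for systems of finite sets, \emph{European J. Combin.} 18 (1997), 125--136.

\bibitem{BT} B. Bollob\'as and A. Thomason, Threshold functions, \emph{Combinatorica} 7 (1987), 35--38.

\bibitem{Ch} D. Cherkashin, On set systems without singleton intersections, \emph{Discrete Math. Lett.} 14 (2024), 85--88.

\bibitem{EKL} D. Ellis, N. Keller and N. Lifshitz, Stability for the complete intersection theorem, and the forbidden intersection problem of Erd\H{o}s and S\'os, \emph{J. Eur. Math. Soc.} 26 (2024); arXiv:1604.06135.

\bibitem{Erdos} P. Erd\H{o}s, Problems and results in graph theory and combinatorial analysis, in \emph{Proc. Fifth British Combinatorial Conference}, Congr. Numer. 15 (1976), 169--192.

\bibitem{EKR} P. Erd\H{o}s, C. Ko and R. Rado, Intersection theorems for systems of finite sets, \emph{Quart. J. Math. Oxford} 12 (1961), 313--320.

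\bibitem{Frankl} P. Frankl, The shifting technique in extremal set theory, in \emph{Surveys in Combinatorics 1987}, Cambridge University Press, 81--110.

\bibitem{FF} P. Frankl and Z. F\"uredi, Forbidding just one intersection, \emph{J. Combin. Theory Ser. A} 39 (1985), 160--176.

\bibitem{FR} P. Frankl and V. R\"odl, Forbidden intersections, \emph{Trans. Amer. Math. Soc.} 300 (1987), 259--286.

\bibitem{FW} P. Frankl and R. M. Wilson, Intersection theorems with geometric consequences, \emph{Combinatorica} 1 (1981), 357--368.

\bibitem{FrRe} E. Friedgut and O. Regev, Kneser graphs are like Swiss cheese, \emph{Discrete Analysis} (2018); arXiv:1702.04073.

\bibitem{KW} V. Kaibel and S. Weltge, A short proof that the extension complexity of the correlation polytope grows exponentially, \emph{Discrete Comput. Geom.} 53 (2015), 397--401.

\bibitem{KLcodes} P. Keevash and E. Long, Frankl--R\"odl-type theorems for codes and permutations, \emph{Trans. Amer. Math. Soc.} 369 (2017), 1147--1162.

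\bibitem{KLiso} P. Keevash and E. Long, Stability for vertex isoperimetry in the cube, \emph{J. Combin. Theory Ser. B} 145 (2020), 113--144.

\bibitem{KMW} P. Keevash, D. Mubayi and R. M. Wilson, Set systems with no singleton intersection, \emph{SIAM J. Discrete Math.} 20 (2006), 1031--1041.

\bibitem{KL} N. Keller and N. Lifshitz, The junta method for hypergraphs and the Erd\H{o}s--Chv\'atal simplex conjecture, \emph{Adv. Math.} 392 (2021), 107991.

\bibitem{KN} A. Kupavskii and F. Noskov, Linear dependencies, polynomial factors in the Duke--Erd\H{o}s forbidden sunflower problem, preprint, 2024.

\bibitem{KSZ} A. Kupavskii, A. Sagdeev and D. Zakharov, Cutting corners, arXiv:2211.17150.

\bibitem{KZ} A. Kupavskii and D. Zakharov, Spread approximations for forbidden intersections problems, \emph{Adv. Math.} 445 (2024), 109653.

\bibitem{Linz} W. Linz, Set systems containing no singleton intersection and the Delsarte number, arXiv:2604.00418.

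\bibitem{Lovasz} L. Lov\'asz, On the Shannon capacity of a graph, \emph{IEEE Trans. Inform. Theory} 25 (1979), 1--7.

\bibitem{MMS} K. Matom\"aki, J. Maynard and X. Shao, Vinogradov's theorem with almost equal summands, \emph{Proc. London Math. Soc.} 115 (2017), 323--347.

\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, preprint, 2022.

\bibitem{Raz} A. A. Razborov, On the distributional complexity of disjointness, \emph{Theoret. Comput. Sci.} 106 (1992), 385--390.

\bibitem{Zhang} H. Zhang, Independent sets in direct products of vertex-transitive graphs, \emph{J. Combin. Theory Ser. B} 102 (2012), 832--838.

\end{thebibliography}

\end{document}
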